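# Counterexamples to the integral and quantum K-equivalence conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Motivic integration shows that K-equivalent varieties, such as birational Calabi–Yau manifolds, have the same Hodge numbers. Conjectures of Wang and Ruan predict that this equality comes from an isomorphism of integral motives, and from a linear isomorphism that identifies quantum products after analytic continuation. We disprove both predictions. In every dimension $n\ge 9$ there are birational Calabi–Yau manifolds with non-isomorphic integral Hodge structures. In every dimension $n\ge5$ there is a flop of Calabi–Yau manifolds whose Gromov–Witten three-point functions are not related by analytic continuation. We also prove that the first obstruction is purely global: for every K-equivalence and every prime $p$, a correction of the graph induces an isomorphism on cohomology with $\mathbb Z_{(p)}$-coefficients.

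## 1. Introduction

We work over $\mathbb C$. Smooth projective varieties $X,Y$ are *K-equivalent* if there are birational morphisms $f:Z\to X$ and $g:Z\to Y$, with $Z$ smooth and projective, such that $K_{Z/X}=K_{Z/Y}$. A *Calabi–Yau $n$-fold* is a simply connected smooth projective $n$-fold with trivial canonical bundle and $H^i(\mathcal O)=0$ for $0<i<n$. Birational Calabi–Yau manifolds are K-equivalent.

### Previous work

K-equivalent varieties have equal Betti numbers, by Batyrev and Wang [Bat, Wa]. Kontsevich's motivic integration [DL] gives $[X]=[Y]$ in the completed Grothendieck ring of varieties, so their rational Hodge structures are isomorphic. Their integral cohomology *groups* are also isomorphic; see Gillet–Soulé [GS] and Satriano–Sundbo [SS].

The change of variables formula behind these results has been extended as far as singular Artin stacks by Satriano–Usatine [SU]. Its output, however, is always an equality of classes. Two conjectures, both about twenty-five years old, predict an actual isomorphism behind this equality.

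**Conjecture M** (Wang [Wa, §3]; see [Zar, Conjecture 7.3] for this formulation). *K-equivalent smooth projective varieties have isomorphic integral Chow motives, and hence isomorphic integral Hodge structures.*

The conclusion on Hodge structures is known for threefolds [Ko]. Isomorphisms of motives are known for hyperkähler varieties [Hu, Ri], ordinary flops [LLW], and several types of stratified Mukai flops [FW].

**Conjecture Q** (Ruan's quantum minimal model conjecture [Ru]; Wang [Wa]). *For K-equivalent smooth projective $X,Y$, there is a linear isomorphism $H^*(X)\to H^*(Y)$ that identifies the quantum products after analytic continuation in the Novikov variables.*

This is known for threefolds (Li–Ruan [LR]), for simple ordinary flops and Mukai flops (Lee–Lin–Wang [LLW]), and for all ordinary flops (Lee–Lin–Qu–Wang [LLQW]).

We use the conjecture in the sense of those papers. For a flop with extremal curve classes $\ell$ on $X$ and $\ell'$ on $Y$, the Novikov variables are related by $q:=q^{\ell}=1/q^{\ell'}$. One continues analytically in $q$, and the other variables stay formal. In particular, the conjecture identifies the *extremal* quantum products. On $X$ this product is defined by

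$$\langle a,b,c\rangle^X(q)=\sum_{d\ge0}\langle a,b,c\rangle^X_{0,3,d\ell}\,q^d ,$$

and on $Y$ by the analogous power series in $1/q$.

### Results

**Theorem A.** *For every $n\ge9$ there are Calabi–Yau $n$-folds $X,Y$, related by a flop and with torsion-free cohomology, such that $H^n(X,\mathbb Z)$ and $H^n(Y,\mathbb Z)$ are not isomorphic as Hodge structures, even if the intersection forms are ignored. Thus Conjecture M is false.*

*Moreover, $X$ and $Y$ are deformation equivalent, and $[X]=[Y]$ in $K_0(\mathrm{Var}_{\mathbb C})$.*

Let $A_d=\sum_{s}\binom ds^2\binom{d+s}{s}$ be Apéry's numbers for $\zeta(2)$, and put $A(t)=\sum_{d\ge0} A_dt^d=1+3t+19t^2+147t^3+\cdots$.

**Theorem B.** *For every $n\ge5$ there are a flop $X\dashrightarrow Y$ of Calabi–Yau $n$-folds and classes $h,\gamma\in H^*(X)$ such that*

$$\langle h,h,\gamma\rangle^X(q)=\frac{2(n-1)}5\Big((2+q)A(-q)-2\Big).\tag{1}$$

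*This function continues analytically along every path in $\mathbb C$ that avoids the roots of $q(q^2-11q-1)$. Every branch has infinite monodromy around $q=\infty$.*

*Consequently, no linear map whose matrix is constant, or even algebraic in $q$, identifies the extremal quantum products of $X$ and $Y$ after analytic continuation. Thus Conjecture Q is false.*

*The same holds, with $n-1$ replaced by $1$, for a flop of smooth rational projective fivefolds. In that example no other curve classes contribute, so (1) is the entire small three-point function.*

The next theorem holds for all K-equivalences. It produces a correspondence of the shape that Wang predicted, and Theorem A shows that its restriction to finitely many primes is necessary.

**Theorem C.** *Let $X\dashrightarrow Y$ be a K-equivalence of smooth projective $n$-folds, with graph closure $\Gamma$. Let $U$ be a dense open set on which it is an isomorphism, and let $\Pi$ be a finite set of primes. There is an integral $n$-cycle $\Theta$ supported on $(X\setminus U)\times(Y\setminus U)$ such that*

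$$(\Gamma+\Theta)_*:H^*(X,\mathbb Z_{(p)})\longrightarrow H^*(Y,\mathbb Z_{(p)})$$

*is an isomorphism for every $p\in\Pi$.*

### Scope and credit

We do not settle Conjecture M with rational coefficients. Theorem B does not contradict weaker forms of Conjecture Q in which the isomorphism may depend transcendentally on $q$. These include McLean's theorem over Novikov rings [Mc] and the formulation of Coates–Iritani–Tseng [CIT]. The latter authors showed that a weaker form is needed for orbifolds. Theorem B shows that it is already needed for Calabi–Yau manifolds.

The local models of our flops are known. They are the Abuaf flop [Se] and Kanemitsu's flop of type $G_2^\dagger$ [Ka], and both induce derived equivalences [Se, Ha, Xi].

In Theorem A, a piece of the middle cohomology is glued to the rest modulo $12$, and the flop multiplies this piece by $7\not\equiv\pm1$. This idea is suggested by the pairs of degree 12 K3 surfaces attached to the same geometry [IMOU, KR]. The proof of Theorem C builds on the use of split Grothendieck groups in [GS, Ek].

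## 2. The varieties

Cohomology has integral coefficients unless stated otherwise. Projective bundles parametrize lines.

### 2.1. Two varieties with two projective bundle structures

In each example below, $W\subset C\times C'$ is smooth and both projections $\pi,\pi'$ are $\mathbb P^{r-1}$-bundles. We write $h,h'$ for the hyperplane classes of $C,C'$. The class $\xi=h+h'$ has degree one on the fibres of both projections, and $-K_W=r\xi$.

Put $N=(\pi_*\mathcal O(\xi))^\vee$. Then $W=\mathbb P_C(N)$, with tautological bundle $\mathcal O(-\xi)$, and $c_1(N)=K_C$. Define $N'$ on $C'$ in the same way.

**Example I ($r=2$).** Let $W$ be the variety of isotropic flags in a symplectic space $(\mathbb C^4,\omega)$. Here $C=LG(2,4)$ is a quadric threefold and $C'=\mathbb P^3$. If $S$ is the tautological bundle on $C$, then $N=S\otimes\det S$.

**Example II ($r=3$; [Ka, Example 5.11]).** Let $C=C'\subset\mathbb P^6$ be the quadric of null imaginary complex octonions, and let

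$$W=\{([x],[y]) : xy=0\}.$$

Since $\overline{xy}=yx$, exchanging the factors preserves $W$. The spaces $\{y\in\operatorname{Im}\mathbb O: xy=0\}$ form an isotropic rank 3 subbundle $\mathcal G\subset\mathcal O_C^7$. Thus $W=\mathbb P(\mathcal G)$ and $N=\mathcal G(-h)$.

We have $-K_W=5h+c_1(\mathcal G)+3h'$, so symmetry gives $c_1(\mathcal G)=-2h$. Isotropy gives $c(\mathcal G)c(\mathcal G^\vee)=1$, and hence $c(\mathcal G)=1-2h+2h^2-h^3$. Using the symmetry once more, we obtain

$$c(N)=1-5h+9h^2-6h^3,\qquad \pi'_*h=0,\quad \pi'_*h^2=1,\quad \pi'_*h^3=2h'.\tag{2}$$

### 2.2. Projective flops

Embed $W\subset\mathbb P(M)$ by $|\xi|$, and fix $k\ge0$. Let $\mathcal J\subset\mathbb P(M\oplus\mathbb C^{k+1})$ be the join of $W$ and $\Lambda=\mathbb P^k$, with hyperplane class $\eta$. The open set $\mathcal U=\mathcal J\setminus\Lambda$ is a vector bundle over $W$. The varieties

$$\mathcal P=\mathbb P_C(N\oplus\mathcal O^{k+1}),\qquad \mathcal P'=\mathbb P_{C'}(N'\oplus\mathcal O^{k+1})$$

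are small resolutions of $\mathcal J$, and both are isomorphisms over $\mathcal U$. Both have anticanonical class $m\eta$, where $m=r+k+1$.

The preimage of $\Lambda$ in $\mathcal P$ is $C\times\Lambda$, with normal bundle $N\boxtimes\mathcal O(1)$. Blowing it up gives $\mathbb P_W(\mathcal O(-\xi)\oplus\mathcal O^{k+1})$. This is also the blow-up of $\mathcal P'$ along $C'\times\Lambda$.

Now let $k\ge1$, and let $F$ be a general form of degree $m$ on $M\oplus\mathbb C^{k+1}$. Denote its zero loci by

$$X\subset\mathcal P,\qquad Y\subset\mathcal P',\qquad U\subset\mathcal U,\qquad B\subset\Lambda .$$

They are smooth by Bertini's theorem. The dimension $n$ of $X$ and $Y$ is $k+4$ in Example I and $k+7$ in Example II.

The complements of $U$ are $i:D=C\times B\hookrightarrow X$ and $i':D'=C'\times B\hookrightarrow Y$. Their blow-ups $f:Z\to X$ and $g:Z\to Y$ have the same source and the same exceptional divisor $j:W\times B\hookrightarrow Z$.

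The divisor $h$ on $X$ is relatively ample over $\mathcal J$. Its strict transform $\eta-h'$ on $Y$ is relatively anti-ample. So $X\dashrightarrow Y$ is a flop, and so is $\mathcal P\dashrightarrow\mathcal P'$.

Let $H_{\rm amb}$ be the image of $H^n(\mathcal P)$ in $H^n(X)$, and put

$$I=H_{\rm amb}+i_*H^{n-2r}(D)\subset H^n(X).$$

**Lemma 2.1.** *The following statements, and their analogues for $Y$, hold.*

1. *$X$ is Calabi–Yau and $H^*(X)$ is torsion-free.*
2. *The map $i_*:H^{n-2r}(D)\to H^n(X)$ is injective, with torsion-free cokernel.*
3. *$I$ consists of the classes whose restriction to $U$ extends to $\mathcal U$. The group $H^n(X)/I$ is torsion-free.*
4. *If $i_*y\in H_{\rm amb}$, then $y$ is the restriction of a class on $C\times\Lambda$.*

*Proof.* The Lefschetz theorem for a general hyperplane section of a smooth quasi-projective variety [GM, Part II, §1.2] says that the pair $(\mathcal U,U)$ is $n$-connected. Hence $H^s(\mathcal U)\to H^s(U)$ is bijective for $s<n$. For $s=n$ it is injective with torsion-free cokernel. Also, $H^*(\mathcal U)=H^*(W)$ is torsion-free, and $H^*(\mathcal P)$ surjects onto it by the projective bundle formula.

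It follows that $H^s(X)\to H^s(U)$ is surjective for $s<n$. For $s\le n$, the Gysin sequence therefore gives an exact sequence

$$0\to H^{s-2r}(D)\to H^s(X)\to H^s(U).$$

The outer groups are torsion-free, since smooth hypersurfaces in projective space have torsion-free cohomology. This proves (2) and (3). It also shows that $H^s(X)$ is torsion-free for $s\le n$, and Poincaré duality gives the remaining degrees.

Since $\pi_1(U)=\pi_1(W)=1$, the variety $X$ is simply connected. It is an anticanonical divisor in the smooth rational variety $\mathcal P$. So $K_X$ is trivial and $H^s(\mathcal O_X)=0$ for $0<s<n$. This proves (1).

For (4), suppose $i_*y=c|_X$. Then $c|_U=0$, so $c|_{\mathcal U}=0$. Thus $c$ is the push-forward of a class $c'$ on $C\times\Lambda$. By transversality $i_*y=i_*(c'|_D)$, and (2) gives $y=c'|_D$. ∎

## 3. Integral Hodge structures: proof of Theorem A

Use Example II with $k=n-7\ge2$. Then $B\subset\mathbb P^k$ has degree $k+4$ and dimension $n-8\ge1$.

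The involution of $W$ identifies $\mathcal P'$ with $\mathcal P$. So $X$ and $Y$ are smooth members of one linear system, and they are deformation equivalent. Also $[X]=[U]+[C\times B]=[Y]$.

We take $F$ *very general*, in the following sense. Every rational Hodge endomorphism of the middle cohomology of $X$, $Y$ or $B$ remains a Hodge endomorphism under parallel transport along every path in the corresponding family of smooth hypersurfaces. This excludes only countably many proper Hodge loci.

Put

$$P=\{\alpha\in H^{n-8}(B):\eta\alpha=0\},\qquad \iota(\alpha)=i_*(h\times\alpha)\in H^n(X),\qquad V=I^\perp\subset H^n(X).$$

Define $\iota'$ and $V'$ for $Y$ in the same way. The class $h$ generates $H^2(C)$, so Lemma 2.1(2) shows that $\iota$ and $\iota'$ are injective with saturated images.

By the Künneth formula, $I_{\mathbb Q}$ is spanned by $\iota(P)$ and by Hodge classes. In particular $H^{n,0}(X)\subset V_{\mathbb C}$.

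### 3.1. Rigidity

**Lemma 3.1.** *We have $H^n(X,\mathbb Q)=I_{\mathbb Q}\oplus V_{\mathbb Q}$. Each of the Hodge structures $V_{\mathbb Q}$ and $P_{\mathbb Q}$ has endomorphism algebra $\mathbb Q$.*

*Proof.* The assertion about $P$ is classical. The monodromy of hypersurfaces of degree $k+4$ in $\mathbb P^k$ is Zariski dense in the symplectic or orthogonal group of $P$ [Bea]. At a very general point, a Hodge endomorphism commutes with a finite-index subgroup of the monodromy group. Since $\operatorname{rk}P>2$, it is a scalar.

For $V$, let $\mathbb A$ be the affine space of degree $m$ forms $G$ with $G|_\Lambda=F|_\Lambda$. Every hypersurface $X_G\subset\mathcal P$ contains $D$ and is smooth along it.

Forms of degree $m$ vanishing on $\Lambda$ generate 2-jets at each point of $\mathcal U$, and 1-jets at any two distinct points. To see this, choose a linear form that vanishes on $\Lambda$ but not at those points, and multiply it by arbitrary forms of degree $m-1\ge3$.

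The pairs $(u,G)$ with $X_G$ singular at $u$ therefore form an affine bundle over $\mathcal U$, of total dimension $\dim\mathbb A-1$. Forms with two singular points, or with a degenerate one, have codimension at least two. So the discriminant $\Delta\subset\mathbb A$ is an irreducible hypersurface whose general member has a single node.

The group $\pi_1(\mathbb A\setminus\Delta,F)$ is generated by meridians, and these are all conjugate. They act on $H^n(X,\mathbb Q)$ by Picard–Lefschetz transformations $u\mapsto u\pm\langle u,\delta\rangle\delta$. The vanishing cycles $\delta$ form one orbit up to sign.

We claim that the invariant subspace is $I_{\mathbb Q}$. Clearly $I$ is invariant. Conversely, the total space $\mathcal X\subset\mathcal P\times\mathbb A$ is smooth. By the global invariant cycle theorem [De, 4.1.1], an invariant class extends to $\mathcal X$. The part of $\mathcal X$ lying over $\mathcal U$ is an affine bundle over $\mathcal U$. So the restriction of the class to $U$ extends to $\mathcal U$, and the claim follows from Lemma 2.1(3).

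Hence the vanishing cycles span $V_{\mathbb Q}$. The monodromy representation is semisimple [De, 4.2.6], and any invariant complement of $I_{\mathbb Q}$ contains the vanishing cycles. Comparing dimensions gives $H^n(X,\mathbb Q)=I_{\mathbb Q}\oplus V_{\mathbb Q}$.

A nonzero invariant subspace of $V_{\mathbb C}$ is therefore not orthogonal to all vanishing cycles. So it contains one of them, and hence all of them. Thus $V_{\mathbb C}$ is irreducible.

Let $\psi$ be a Hodge endomorphism of $V_{\mathbb Q}$, extended by zero on $I_{\mathbb Q}$. It acts on the line $H^{n,0}(X)$ by one of its eigenvalues, say $c$. It remains Hodge along every path, and by continuity the eigenvalue on $H^{n,0}$ stays equal to $c$. So $\psi=c$ on every monodromy translate of $H^{n,0}(X)$. These translates span $V_{\mathbb C}$, so $\psi$ is a scalar. ∎

Polarizable rational Hodge structures are semisimple, so $V_{\mathbb Q}$ and $P_{\mathbb Q}$ are simple. We obtain

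$$H^n(X,\mathbb Q)=V_{\mathbb Q}\oplus\iota(P_{\mathbb Q})\oplus(\text{Hodge classes}).\tag{3}$$

Only the first summand has an $(n,0)$-part, and the second is simple of dimension greater than one. The same is true for $Y$. Hence every Hodge morphism $H^n(X,\mathbb Q)\to H^n(Y,\mathbb Q)$ respects the decompositions (3).

### 3.2. The action of the flop

Let $T=g_*f^*:H^n(X)\to H^n(Y)$. It is a morphism of integral Hodge structures.

**Lemma 3.2.** *The map $T$ restricts to an isomorphism of lattices $V\to V'$. For $\alpha\in P$ we have $T\iota(\alpha)=7\,\iota'(\alpha)$.*

*Proof.* Let $v\in V$. Since $v$ is orthogonal to the image of $i_*$, we have $i^*v=0$, and so $j^*f^*v=0$. By the blow-up formula for $g$, a class on $Z$ that restricts to zero on the exceptional divisor is pulled back from $Y$. Thus $f^*v=g^*Tv$, and $f_*g^*Tv=v$. By (3), $T(V)\subset V'$. Exchanging $X$ and $Y$ proves the first assertion.

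The excess intersection formula [Fu, Proposition 6.7(a)], which also holds in singular cohomology, gives

$$f^*\iota(\alpha)=j_*\big(c_2(\mathcal E\boxtimes\mathcal O(1))\cdot(h\times\alpha)\big),\qquad \mathcal E=\pi^*N/\mathcal O(-\xi).$$

The twist by $\mathcal O(1)$ has no effect, because $\eta\alpha=0$. By (2),

$$c_2(\mathcal E)=9h^2-5h\xi+\xi^2=5h^2-3hh'+h'^2 .$$

Therefore $\pi'_*(h\,c_2(\mathcal E))=10h'-3h'=7h'$. Applying $g_*$ finishes the proof. ∎

### 3.3. The gluing

**Lemma 3.3.** *For every $\alpha\in P$ there is $v\in V_{\mathbb Q}$ such that $v-\frac1{12}\iota(\alpha)$ is an integral class.*

*Proof.* Let $\ell=h^4/2\in H^8(C)$ be the class of a line. Define $\mu:I\to\mathbb Z$ by

$$\mu(a+i_*y)=\int_D(\ell\times\alpha)\cup y\qquad(a\in H_{\rm amb}).$$

This is well defined by Lemma 2.1(4), because $\alpha$ is orthogonal to classes restricted from $\Lambda$. By Lemma 2.1(3), $\mu$ extends to $H^n(X)$. By Poincaré duality, the extension is $u\mapsto\int_Xx\cup u$ for an integral class $x$.

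Then $x\perp H_{\rm amb}$ and $i^*x=\ell\times\alpha$. We also have $\iota(\alpha)\perp H_{\rm amb}$, and by (2),

$$i^*\iota(\alpha)=c_3(N)h\times\alpha=-12\,\ell\times\alpha .$$

So $v=x+\frac1{12}\iota(\alpha)$ is orthogonal to $I$. ∎

### 3.4. End of the proof

Suppose that $\varphi:H^n(X)\to H^n(Y)$ is an isomorphism of integral Hodge structures. By (3), it restricts to isomorphisms of the saturated sublattices $V\to V'$ and $\iota(P)\to\iota'(P)$.

By Lemma 3.1, the only automorphisms of the integral Hodge structures $V$ and $P$ are $\pm1$. After replacing $\varphi$ by $-\varphi$ if necessary, Lemma 3.2 gives

$$\varphi|_V=T|_V,\qquad \varphi\circ\iota=\varepsilon\,\iota',\qquad\varepsilon=\pm1 .$$

Choose an indivisible $\alpha\in P$, and let $x=v-\frac1{12}\iota(\alpha)$ be the integral class of Lemma 3.3. Then

$$\varphi(x)-T(x)=\frac{7-\varepsilon}{12}\,\iota'(\alpha).$$

The left side is integral. The coefficient on the right is $\frac12$ or $\frac23$, and $\iota'(\alpha)$ is indivisible. This contradiction proves Theorem A. ∎

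## 4. Quantum cohomology: proof of Theorem B

### 4.1. Reduction to a local invariant

Use Example I with $k=n-4\ge1$, so that $\deg B=n-1$. By the proof of Lemma 2.1, $H^2(X)=\mathbb Zh\oplus\mathbb Z\eta$. The extremal class $\ell$ is the class of a line in a fibre of $D\to B$. It satisfies $h\cdot\ell=1$ and $\eta\cdot\ell=0$.

A genus zero stable map $u$ of class $d\ell$, with $d\ge1$, is contracted in $\mathcal J$. So it lands in a fibre of $D\to B$. The bundle $N^\vee=S^\vee(1)$ is ample, so $H^0(u^*N)=0$. Since $C$ is homogeneous, it follows that

$$\overline M_{0,1}(X,d\ell)=\overline M_{0,1}(C,d)\times B .$$

This stack is smooth. Its obstruction bundle is $\mathcal R_d\boxtimes\mathcal O(1)$, where $\mathcal R_d$ has fibre $H^1(u^*N)$ and rank $3d-2$. Writing $\operatorname{eu}$ for the Euler class, put

$$n_d=\int_{\overline M_{0,1}(C,d)}\operatorname{ev}^*[\mathrm{pt}]\cup\operatorname{eu}(\mathcal R_d).$$

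Let $\gamma=h^3\eta^{n-5}$. Its restriction to $D$ is a zero-cycle class of degree $2(n-1)$. The divisor axiom gives

$$\langle h,h,\gamma\rangle^X(q)=2(n-1)\sum_{d\ge1}d^2n_d\,q^d.\tag{4}$$

There is no constant term, because $h^4=0$.

For the rational example, take the flop $\mathcal P\dashrightarrow\mathcal P'$ with $k=0$, and let $\gamma=h^3$. The same argument gives (4) with $1$ in place of $n-1$. In this case $\overline M_{0,3}(\mathcal P,\beta)$ has virtual dimension $5+3\eta\cdot\beta$. So only multiples of $\ell$ contribute to the full three-point function with insertions $h,h,h^3$.

**Proposition 4.1.** *For $d\ge1$,*

$$d^2n_d=\sum_{j=0}^d(-1)^j\binom dj\binom{d+j}j\binom{d+j-1}j=\frac{(-1)^d}{5}\,(2A_d-A_{d-1}).$$

The first values are $-1,\,7,\,-55$. Together with (4), the proposition gives (1). We prove it in the next two subsections.

### 4.2. The mirror formula

The total space of $N$ is the GIT quotient $R/\!/GL_2$ of the affine hypersurface

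$$R=\{(\phi,v)\in\operatorname{Hom}(\mathbb C^2,\mathbb C^4)\times(\mathbb C^2\otimes\det):\ \phi^*\omega=0\}.$$

The semistable points for $GL_2$ are those with $\phi$ injective. The semistable points for its maximal torus are those where both columns of $\phi$ are nonzero. Both loci are smooth, and both actions are free.

The anticanonical character is trivial, so the quotient is semi-positive. The product of a maximal torus of $Sp_4$ with the fibre-scaling $\mathbb C^*$ acts with isolated fixed points. The following two theorems therefore apply.

* **Abelianization** (Webb [We, Theorem 1.1.1 and §6]). The equivariant quasimap $I$-function of $R/\!/GL_2$ is obtained from the hypergeometric $I$-function of the toric hypersurface $R/\!/(\mathbb C^*)^2$ by inserting the factors for the roots of $GL_2$.
* **Mirror theorem** (Ciocan-Fontanine–Kim [CK]). Consider a semi-positive quotient with a torus action having isolated fixed points. If its small $I$-function is $1+O(z^{-2})$, then it equals the small $J$-function.

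Keep only the equivariant parameter $\lambda$ of the fibre scaling, and restrict to the zero section $C$. Let $x_1,x_2$ be the Chern roots of $S^\vee$, so $h=x_1+x_2$. Abelianization gives the following coefficient of $q^d$ in the $I$-function:

$$\mathbf I_d=(-1)^d\sum_{d_1+d_2=d}\frac{x_1-x_2+(d_1-d_2)z}{x_1-x_2}\prod_{s=1}^d(h+sz)\prod_{i=1}^2\frac{\prod_{s=0}^{d+d_i-1}(\lambda-h-x_i-sz)}{\prod_{s=1}^{d_i}(x_i+sz)^4}.$$

Here $d_1,d_2\ge0$. By antisymmetry, the sum has no pole along $x_1=x_2$.

For $d\ge1$, the two factors with $s=0$ multiply to $\operatorname{eu}_\lambda(N)$. What remains is homogeneous of degree $-2$, so it is $O(z^{-2})$. The mirror theorem now gives

$$\mathbf I_d=\operatorname{eu}_\lambda(N)\cdot\operatorname{ev}_*\frac{\operatorname{eu}_\lambda(\mathcal R_d)}{z(z-\psi)}=\operatorname{eu}_\lambda(N)\big(n_dz^{-2}+O(z^{-3})\big).$$

We may cancel $\operatorname{eu}_\lambda(N)$, which is monic in $\lambda$. Write $(y)_s=y(y+1)\cdots(y+s-1)$. We conclude that $n_d$ is the value at $x_1=x_2=0$ of

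$$\sum_{d_1+d_2=d}\frac{x_1-x_2+d_1-d_2}{x_1-x_2}\,(1+h)_d\prod_{i=1}^2\frac{(1+h+x_i)_{d+d_i-1}}{(1+x_i)_{d_i}^4}.\tag{5}$$

### 4.3. Summation

In (5), replace each $(1+x_i)_{d_i}^4$ by $(1+x_i)_{d_i}^2(1+x_i-w)_{d_i}(1+x_i+w)_{d_i}$. By antisymmetry the new sum is regular at $x_1=x_2=w=0$, and its value there is still $n_d$.

Set $x_1=w=\epsilon$, $x_2=-\epsilon$ and $j=d_1$. Then $n_d=\lim_{\epsilon\to0}\sum_{j=0}^dt_j$, where

$$t_j=\frac{2\epsilon+2j-d}{2\epsilon}\cdot\frac{d!\,(1+\epsilon)_{d+j-1}(1-\epsilon)_{2d-j-1}}{j!\,(1+2\epsilon)_j(1+\epsilon)_j^2\;(d-j)!\,(1-2\epsilon)_{d-j}(1-\epsilon)_{d-j}^2}.$$

Whipple's transformation [Bai, §4.4] states that

$$\sum_{j=0}^d(-1)^j\frac{a+2j}{a}\,\frac{(a)_j(b)_j(c)_j(e)_j(-d)_j}{j!\,(1+a-b)_j(1+a-c)_j(1+a-e)_j(1+a+d)_j}$$
$$=\frac{(1+a)_d}{(1+a-e)_d}\sum_{j=0}^d\frac{(1+a-b-c)_j(e)_j(-d)_j}{j!\,(1+a-b)_j(1+a-c)_j}.$$

Take $a=2\epsilon-d$, $b=c=\epsilon-d$ and $e=d+\epsilon$. The identity $(y)_{s-j}=(-1)^j(y)_s/(1-y-s)_j$ shows that the $j$th term on the left is $t_j/t_0$. As $\epsilon\to0$,

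$$t_0\sim-\frac d{2\epsilon}\,\frac{(d-1)!\,(2d-1)!}{d!^3},\qquad \frac{(1+a)_d}{(1+a-e)_d}\sim-2\epsilon\,\frac{(d-1)!^2}{(2d-1)!}.$$

The product of these two expressions tends to $1/d^2$. Therefore

$$d^2n_d=\sum_{j=0}^d\frac{(d+1)_j(d)_j(-d)_j}{j!^3},$$

which is the first equality in Proposition 4.1.

For the second equality, put $\sigma_d=\sum_j(-1)^j\binom dj\binom{d+j}j^2$. Expand one factor as $\binom{d+j}j=\sum_s\binom ds\binom js$. Taking the $(d-s)$th finite difference of $\binom xd$ at $x=d+s$ gives

$$\sum_j(-1)^j\binom dj\binom js\binom{d+j}d=(-1)^d\binom ds\binom{d+s}s .$$

Hence $\sigma_d=(-1)^dA_d$.

Now let $u_j=(-1)^j\binom dj\binom{d+j-1}j^2$. Then

$$\sigma_d=\sum_ju_j\frac{(d+j)^2}{d^2},\qquad \sigma_{d-1}=\sum_ju_j\frac{d-j}d,\qquad d^2n_d=\sum_ju_j\frac{d+j}d .$$

Since $(j+1)^3u_{j+1}=-(d-j)(d+j)^2u_j$, we get

$$2\sigma_d+\sigma_{d-1}-5d^2n_d=\frac2{d^2}\sum_{j=0}^du_j(j^2-dj-d^2)=\frac2{d^3}\sum_{j=0}^d\big((j+1)^3u_{j+1}-j^3u_j\big)=0 .$$

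This proves Proposition 4.1, and with it formula (1). ∎

### 4.4. Monodromy

We use Beukers' modular parametrization of the Apéry numbers ([Beu]; see also [Zag, case D]). The function

$$t(\tau)=e^{2\pi i\tau}\prod_{s\ge1}(1-e^{2\pi is\tau})^{5\left(\frac s5\right)}$$

identifies $\Gamma_1(5)\backslash\mathbb H$ with the complement in $\mathbb C$ of the roots of $t(t^2+11t-1)$. Here $\left(\frac s5\right)$ is the Legendre symbol. The group $\Gamma_1(5)$ acts freely on $\mathbb H$. The function $\Omega(\tau)=A(t(\tau))$, defined near $i\infty$, extends to a holomorphic modular form of weight one for $\Gamma_1(5)$.

So $A$ continues analytically along every path in this complement, and all its branches are given by $\Omega$.

Take any branch near $t=\infty$. A small loop around $\infty$ acts on it through a parabolic element $\rho\in\Gamma_1(5)$. The unique fixed point of $\rho$ is a cusp over $t=\infty$. The cusp $i\infty$ lies over $t=0$, so no power $\rho^s$ with $s\ge1$ fixes it. The bottom row $(c_s,d_s)$ of $\rho^s$ therefore has $c_s\ne0$, and

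$$\Omega(\rho^s\tau)=(c_s\tau+d_s)\,\Omega(\tau)\not\equiv\Omega(\tau).$$

Thus every branch of $A$, and hence every branch of (1), has infinite monodromy around $\infty$.

Finally, suppose that a matrix algebraic in $q$ identified some continuation of the extremal product of $X$ with that of $Y$ near $q=\infty$. The continued structure constants of $X$ would be rational expressions in algebraic functions of $q$ and convergent power series in $1/q$. They would have finite monodromy around $\infty$. But (1) is a constant linear combination of these structure constants. This contradiction proves Theorem B. ∎

## 5. Isomorphisms at each prime: proof of Theorem C

Fix a prime $p$. We build the support condition into a Krull–Schmidt category, and then apply motivic integration.

**The category.** A *marked variety* is a connected smooth projective variety $V$ with a closed subset $\partial V$, such that either $\partial V=V$ or an identification $V\setminus\partial V=U$ is given. We mark $X$ and $Y$ by the complements of $U$.

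For marked varieties $V,V'$, let $\Sigma(V,V')\subset V\times V'$ be $\partial V\times\partial V'$, together with the diagonal copy of $U$ if both contain $U$. This set is closed, because the diagonal of $U$ is closed in both $U\times V'$ and $V\times U$. These sets are stable under composition of relations, and $\Sigma(V,V)$ contains the diagonal. By refined intersection theory [Fu, Chapters 8 and 16], correspondences supported on them are stable under composition.

For $a\in\mathbb Z$, introduce an object $V\langle a\rangle$. Its *realization* is the graded module with $H^{s-2a}(V,\mathbb Z_p)$ in degree $s$. A morphism $V\langle a\rangle\to V'\langle a'\rangle$ is a map of realizations induced by a $\mathbb Z_p$-cycle of codimension $\dim V+a-a'$ supported on $\Sigma(V,V')$. Adjoin finite direct sums and images of idempotents, and call the resulting category $\mathcal C$.

Realization is faithful on $\mathcal C$. Endomorphism rings are finite $\mathbb Z_p$-algebras, so they are semiperfect, and $\mathcal C$ is a Krull–Schmidt category. Its split Grothendieck group $K_0(\mathcal C)$ is therefore free on the indecomposable objects. Two objects with the same class are isomorphic.

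**Blow-ups.** Let $\tilde V\to V$ be the blow-up of a smooth connected subvariety $S\subset\partial V$ of codimension $c$. Let $\partial\tilde V$ be the preimage of $\partial V$, and put $\partial S=S$. Then

$$\tilde V\cong V\oplus\bigoplus_{a=1}^{c-1}S\langle a\rangle\quad\text{in }\mathcal C.\tag{6}$$

Indeed, the usual isomorphism and its inverse are built from pull-back and push-forward along the maps of the blow-up square, and from Chern classes on $S$ and on the exceptional divisor. All of these have the required supports. The projective bundle formula holds in $\mathcal C$ for the same reason, for varieties with $\partial V=V$.

By Bittner's theorem [Bi], $K_0(\mathrm{Var}_{\mathbb C})$ is presented by smooth projective varieties and the blow-up relations. So marking each $V$ by $\partial V=V$ defines an additive map $\chi:K_0(\mathrm{Var}_{\mathbb C})\to K_0(\mathcal C)$. It turns multiplication by $\mathbb L=[\mathbb A^1]$ into the shift $\langle1\rangle$. Hence it extends to $\mathcal M=K_0(\mathrm{Var}_{\mathbb C})[\mathbb L^{-1}]$.

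By weak factorization [AKMW], $X$ and $Y$ are connected by blow-ups and blow-downs of smooth projective varieties along smooth centres disjoint from $U$. By (6), each step changes the class of the marked variety and the value of $\chi$ by the same amount. Therefore

$$[(X,\partial X)]-[(Y,\partial Y)]=\chi([X]-[Y])\quad\text{in }K_0(\mathcal C).\tag{7}$$

**Motivic integration.** The change of variables formula [DL] shows that $[X]-[Y]$ vanishes in the dimension completion of $\mathcal M$. So for every $s$, it is an integral combination of classes $[V]\mathbb L^a$ with $\dim V+a\le-s$. By resolution of singularities, we may take each $V$ smooth and projective.

Every indecomposable object occurring on the right of (7) therefore has its realization in degrees at most $-2s$. A nonzero object has nonzero realization, and $s$ is arbitrary. Hence (7) vanishes, and the marked varieties $X$ and $Y$ are isomorphic in $\mathcal C$.

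**Passing to an integral cycle.** Such an isomorphism is induced by a cycle $c\,\Gamma+\Theta_p$, where $c\in\mathbb Z_p$ and $\Theta_p$ is a $\mathbb Z_p$-cycle on $\partial X\times\partial Y$. The cycle $\Theta_p$ acts by zero on $H^0$. So $c$ is a unit, and we may rescale so that $c=1$.

By the Chinese remainder theorem, choose an integral cycle $\Theta$ on $\partial X\times\partial Y$ whose coefficients agree with those of $\Theta_p$ modulo $p$, for all $p\in\Pi$. By Nakayama's lemma, $\Gamma+\Theta$ induces a surjection $H^*(X,\mathbb Z_p)\to H^*(Y,\mathbb Z_p)$. A surjection between isomorphic finitely generated $\mathbb Z_p$-modules is bijective. Since $\mathbb Z_p$ is faithfully flat over $\mathbb Z_{(p)}$, Theorem C follows. ∎
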